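\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\con}{\leftrightarrow}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\hgt}{\operatorname{ht}}

\title{Scaling limits of the biased random walk\\ on the planar percolation cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the sharp tail of the trapping times of the biased random walk on the supercritical percolation cluster of $\Z^2$. For a bias of irrational slope we deduce stable limit laws, with fractional kinetics in the transverse direction. For a strong bias of rational slope we show that the rescaled walk converges only along subsequences. At the critical bias the speed is zero and the displacement is of order $n/\log n$. This confirms, in the plane, predictions of Fribergh and Hammond.
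\end{abstract}

\section{Introduction}

This paper identifies the scaling limits of a particle driven by a constant field through a randomly diluted plane. Keep each edge of $\Z^2$ with probability $p\in(1/2,1)$, fix $\ell\in\R^2\setminus\{0\}$, and give each open edge $[x,y]$ the conductance $e^{\ell\cdot(x+y)}$. The biased walk $X$ starts at the origin and moves along open edges with probabilities proportional to their conductances. We write $\Pb$ for its law averaged over the environment, given that the origin lies in the infinite cluster.

The field pushes the walk into dead ends, which it can leave only by moving against the field. Berger, Gantert and Peres \cite{BGP} and Sznitman \cite{Sz} proved that the speed is positive for a weak bias and zero for a strong one. Fribergh and Hammond \cite{FH} found an exponent $\gamma$, inversely proportional to $|\ell|$, such that the speed is positive for $\gamma>1$, the displacement is $n^{\gamma+o(1)}$ for $\gamma\le1$, and the central limit theorem holds for $\gamma>2$. Bowditch and Croydon \cite{BC} showed that the fluctuation exponent is $1/\gamma$ for $1<\gamma<2$.

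For $\gamma\le2$ these results give exponents, and no limit laws. Fribergh and Hammond raised the problem of the scaling limit \cite[Section 1.6.1]{FH}; see also \cite[Section 1.10]{Ha}. They predicted stable behaviour for irrational directions and a persistent periodicity for rational ones. They also conjectured that the speed vanishes at $\gamma=1$ \cite[Remark 1.3]{FH}. Results of this kind are known on Galton--Watson trees \cite{BFGH,BH,Ha}, for heavy-tailed positive conductances \cite{FK}, and on a ladder \cite{LM}. We prove them here on $\Z^2$, for every $p\in(1/2,1)$.

Our point of view resembles that of the randomly trapped random walks of Ben Arous, Cabezas, \v Cern\'y and Royfman \cite{BCCR}. There a geometric trap is replaced by the law of the delay it causes, the delays are collected in a random measure, and the limit process is obtained by inverting the mass of the limiting measure. Their model of transparent traps shows that two quantities matter: how long a trap holds the walk, and how likely the walk is to notice it. The underlying walk in \cite{BCCR} is the simple walk on $\Z$, so their theorems do not apply here, but this description of a trap does.

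In the plane the second quantity is decisive. A trap of depth $h$ is bounded by two dual paths that leave a common point and avoid each other. They drift apart, so the mouth of the trap has width of order $\sqrt h$ \cite[Section 1.3]{FH}. The trap therefore has no single entrance and is not a chain of independent pieces. This is unlike the traps on trees, and unlike long finite clusters in dimension three and higher \cite{AK,FH2}. The avoidance makes the trap rarer by a factor $h^{-1/2}$, but the chance that the walk falls in is proportional to the width of the mouth. The two effects cancel, because the distance between the paths is asymptotically a martingale. Once inside, the walk escapes around the end of one path or the other. These two exits act as conductances in parallel, and the tail of the delay factorizes into two Laplace transforms, each governed by a renewal theorem.

Several tools are borrowed. The decomposition of a subcritical cluster at cut points is due to \cite{CCC,CI}, and we derive the version we need by a surgery in the style of \cite{Ke}. The description of long finite planar clusters by two dual clusters that repel each other is due to Campanino, Ioffe and Louidor \cite{CIL}. The renewal theorem was applied along traps in \cite{BH}.

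\section{Statement of results}

We first fix the notation and describe the limiting processes. By symmetry we assume $\ell\cdot e_1\ge\ell\cdot e_2\ge0$, and we set
\[
u(x)=\frac{\ell\cdot x}{\ell\cdot e_1},\qquad \beta=e^{2\ell\cdot e_1}>1 .
\]
We call $u(x)$ the \emph{level} of $x$. The words high, low, above and below refer to levels, so the walk drifts upwards. The level of an edge is that of its midpoint, and an open edge $e$ has conductance $\beta^{u(e)}$. The direction is \emph{rational} if $u(\Z^2)=\delta\Z$ for some $\delta>0$, and \emph{irrational} otherwise.

A dual edge is open when the primal edge crossing it is closed. The dual percolation is subcritical. Let $\xi\in(0,\infty)$ be the largest number such that, for all dual vertices $x,y$,
\begin{equation}\label{e:xi}
P(x\con y)\le e^{-\xi|u(x)-u(y)|},\qquad\text{and put}\qquad \gamma=\frac{2\xi}{\log\beta}.
\end{equation}
This is the exponent of \cite{FH}; see Remark 1.6 there. Let $\tau_1<\tau_2<\cdots$ be Sznitman's regeneration times, recalled in the Appendix. Put $\mathbf m=\E[X_{\tau_2}-X_{\tau_1}]$ and $\mu=u(\mathbf m)>0$, and let $\mathbf m^\perp$ be a unit vector orthogonal to $\mathbf m$.

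\begin{definition}[Fractional kinetics]
For a subordinator $V$ write $V^{-1}_t=\inf\{s:V_s>t\}$. If $V$ is stable and $B$ is an independent Brownian motion, then $B(V^{-1}_\cdot)$ is called a fractional kinetics process.
\end{definition}

\subsection{Tail theorem}

Our main result describes the delays. It holds for all $p\in(1/2,1)$ and $\ell\ne0$.

\begin{theorem}\label{t:tail}
There is a continuous function $\Phi:\R\to(0,\infty)$ such that, as $t\to\infty$,
\[
\Pb(\tau_2-\tau_1>t)=t^{-\gamma}\bigl(\Phi(\log t)+o(1)\bigr).
\]
\begin{itemize}
\item[(i)] If the direction is irrational, then $\Phi$ is constant.
\item[(ii)] If the direction is rational, then $\Phi$ has period $\delta\log\beta$.
\item[(iii)] For each $p$ and each rational direction, $\Phi$ is nonconstant when $|\ell|$ is large enough.
\end{itemize}
\end{theorem}

Formula \eqref{e:Phi} expresses $\Phi/\mu$ through the environment alone.

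\subsection{Convergence theorems}

All limits below are under $\Pb$.

\subsubsection{The sub-ballistic regime}
For $\gamma<1$ and $a\in\R$, let $V^a$ be the driftless subordinator whose L\'evy measure gives mass $x^{-\gamma}\Phi(a+\log x)$ to $(x,\infty)$. Let $B$ be an independent standard Brownian motion.

\begin{theorem}\label{t:sub}
Let $\gamma<1$. There is $\sigma>0$ such that the following holds.
\begin{itemize}
\item[(i)] If the direction is irrational, then $V=V^0$ is $\gamma$-stable, and
\[
\bigl(n^{-\gamma}X_{\lfloor nt\rfloor},\ n^{-\gamma/2}X_{\lfloor nt\rfloor}\cdot\mathbf m^\perp\bigr)_{t\ge0}
\longrightarrow\bigl(V^{-1}_t\,\mathbf m,\ \sigma B(V^{-1}_t)\bigr)_{t\ge0}
\]
in distribution for the $J_1$-topology.
\item[(ii)] If the direction is rational, the same convergence holds with $V=V^a$ along every sequence on which $\log n\to a$ modulo $\delta\log\beta$. If $\Phi$ is nonconstant, in particular if $|\ell|$ is large, then $n^{-\gamma}X_n$ does not converge in distribution.
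\end{itemize}
\end{theorem}

\subsubsection{The critical and ballistic regimes}
Let $\mathbf v=\lim X_n/n$, and let $\bar\Phi$ be the mean value of $\Phi$.

\begin{theorem}\label{t:crit}
\begin{itemize}
\item[(i)] If $\gamma=1$, then $\mathbf v=0$ and $n^{-1}(\log n)X_n\to\mathbf m/\bar\Phi$ in probability.
\item[(ii)] If $1<\gamma<2$ and the direction is irrational, then $n^{-1/\gamma}(X_n-n\mathbf v)$ converges in distribution to $-S\mathbf v$, where $S$ is a nondegenerate centred $\gamma$-stable variable, totally skewed to the right.
\item[(iii)] If $\gamma=2$, then $(n\log n)^{-1/2}(X_n-n\mathbf v)$ converges in distribution to $S\mathbf v$, where $S$ is a nondegenerate centred Gaussian variable.
\end{itemize}
\end{theorem}

\begin{remark}
We do not decide whether $\Phi$ is nonconstant for every strength of the bias in a rational direction. The nonconvergence theorem on trees \cite{BFGH} also assumes a large bias. Our proofs use planar duality throughout and concern only $\Z^2$.
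\end{remark}

The paper is arranged as follows. Section~\ref{s:dual} treats one long dual cluster, and then two that avoid each other. Section~\ref{s:traps} defines the traps and computes their total weight. Section~\ref{s:walk} describes the walk near a trap. The theorems are proved in Section~\ref{s:proofs}. The Appendix collects the known results that we use.

Constants $c,C$ may depend on $p$ and $\ell$ and change from line to line. In Sections~\ref{s:dual}--\ref{s:walk} and \ref{ss:tail}, $n$ is a large real parameter and
\[
r=(\log n)^2,\qquad\rho=(\log n)^3,\qquad g=(\log n)^5 .
\]

\section{Dual clusters}\label{s:dual}

In this section and the next, edges, paths and clusters are dual unless we call them primal. We shift coordinates so that the dual lattice is $\Z^2$.

\subsection{Cut points}

For an interval $J$, let $E_J$ be the set of edges with level in $J$. For a finite connected edge set $A\subset E_J$, let $\partial A$ be the set of edges outside $A$ that share a vertex with $A$. The \emph{weight}
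\[
w_J(A)=(1-p)^{|A|}p^{|\partial A\cap E_J|}
\]
is the probability that $A$ is an open cluster of $E_J$.

\begin{definition}
A vertex $z$ is a \emph{cut point} of $A$ if the edges of $A$ with level in $[u(z)-1,u(z)+1]$ are exactly $[z-e_1,z]$ and $[z,z+e_1]$.

A \emph{tail} at $z$ is a finite connected edge set whose only edge of level at least $u(z)-1$ is $[z-e_1,z]$. It is a \emph{bridge} from $z$ to $z'$ if, in addition, its only edge of level at most $u(z')+1$ is $[z',z'+e_1]$. The weight $w$ is computed with $J=(-\infty,u(z))$ for a tail, and with $J=[u(z'),u(z))$ for a bridge. The height $\hgt$ is $u(z)$ minus the lowest level of a vertex. Tails and bridges without cut points are \emph{irreducible}.
\end{definition}

The levels of adjacent edges differ by at most $1$. Hence a cut point $z$ splits a connected set $A$ into two connected parts that share only $z$. An edge of $\partial A$ touches the lower part if its level is less than $u(z)$, and touches the upper part otherwise. So the weight of $A$ is the product of the weights of the parts, each computed in its own slab. The other cut points of $A$ are exactly those of the two parts.

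Thus a bridge is a unique concatenation of irreducible bridges, and a tail is such a concatenation, possibly empty, followed by an irreducible tail. We call $A$ \emph{regular} if cutting it at all its cut points leaves parts of diameter at most $\rho$.

\subsection{One long cluster}

The next proposition is a form of the mass gap of \cite{CCC,CI}.

\begin{proposition}\label{p:gap}
Let $u(x)-u(y)=h\ge0$, let $s\ge0$, and let $J$ be any interval. The probability that $x$ and $y$ lie in a cluster of $E_J$ that has diameter at least $s$ and no cut point with level in $(u(y),u(x))$ is at most $Ce^{-\xi h-cs}$.
\end{proposition}

\begin{proof}
Call the cluster $A$. Its size has an exponential tail. By interpolation it is therefore enough to prove the bound $Ce^{-(\xi+c)h}$, and we may assume $|A|\le Kh$ for a constant $K$.

Fix a large $m$, and choose $N=\lfloor h/2m\rfloor$ disjoint intervals $J_i=[b_i-m,b_i+m)$ in $[u(y),u(x)]$. Call $i$ a \emph{neck} if the edges of $A$ with level in $[b_i-8,b_i+8]$ form a set of diameter at most $10Km$.

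\emph{Few necks.} Each $A\cap E_{J_i}$ contains a path crossing the slab. This path splits into two paths along each of which the level changes by at least $m-10$. For large $h$, at least $3N/4$ indices satisfy $|A\cap E_{J_i}|\le10Km$. If such an index is not a neck, then a second component of $A\cap E_{J_i}$ has an edge with level within $8$ of $b_i$. Since $A$ is connected, this component reaches the boundary of the slab and supplies a third such path.

If there are fewer than $N/2$ necks, we thus find $N'=\lceil9N/4\rceil$ edge-disjoint open paths of this kind. List their starting points in the order of a tour of $A$ from $x$ of length at most $2Kh$. There are at most $(CKm)^{2N'}$ possible lists. By \eqref{e:xi} and exponential decay, a path from a given point has probability at most $Cm^4e^{-\xi m}$. The BK inequality gives the bound $(C_Km^8e^{-\xi m})^{N'}$, which is at most $Ce^{-17\xi h/16}$ once $m$ is large.

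\emph{Many necks.} At a neck $i$, with $b=b_i$, we can operate as follows. Pick a vertex $z$ of $A$ with $u(z)\in[b,b+1)$. Delete the edges with level in $[b-5,b+5]$, and add the segment from $z-5e_1$ to $z+5e_1$. Join each endpoint of a deleted edge of level below $b-4$ to $z-5e_1$, by a path of bounded length with levels in $(b-7,b-2)$. Join those above $b+4$ to $z+5e_1$ in the same way, with levels in $(b+3,b+8)$. Such paths exist because a step $\pm e_2$ can be compensated by a step $\mp e_1$.

Operate at each neck in a set $S$. The result $A'$ is connected and contains $x$ and $y$, and $w_J(A')\ge c^{|S|}w_J(A)$. Its cut points with level in $(u(y),u(x))$ lie within $9$ of the levels $b_i$, $i\in S$, and there is one near each of these. So $A'$ determines $S$. It determines $A$ up to $C^{|S|}$ choices, since all changes are within a bounded distance of the new segments. Summing over the sets $A$ with at least $N/2$ necks and over all $S$, we get
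\[
(1+c/C)^{N/2}\sum_Aw_J(A)\le\sum_{A'}w_J(A')\le P(x\con y)\le e^{-\xi h}.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:renew}
\begin{itemize}
\item[(i)] For $x,y,h,J$ as above, the probability that $x$ and $y$ lie in a cluster of $E_J$ that is not regular is at most $C(1+h)^8e^{-\xi h-c\rho}$.
\item[(ii)] On irreducible bridges from $0$, and on irreducible tails at $0$, the weights $w(A)e^{\xi\hgt(A)}$ define finite measures under which the diameter has an exponential tail. On bridges the total mass is $1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We may assume that the diameter is at most $\rho+h^2$. Cut at the cut points with level in $(u(y),u(x))$. Some part has diameter greater than $\rho$. Sum over its two ends, which are cut points or one of $x,y$. Apply Proposition~\ref{p:gap} in its slab and \eqref{e:xi} in the slabs above and below; the three slabs are independent.

(ii) The first claim follows from Proposition~\ref{p:gap}. Let $F(b)=\sum w(A)e^{b\hgt(A)}$, summed over irreducible bridges. It is finite and continuous near $\xi$. The same sum over all bridges is $\sum_{j\ge1}F(b)^j$. This is finite for $0<b<\xi$, by \eqref{e:xi} and exponential decay. So $F(\xi)\le1$.

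Suppose that $F(\xi)<1$. Cutting a cluster at its first and last cut points between two given vertices, we get $P(0\con z)\le Ce^{-b|u(z)|}$ for some $b>\xi$. Since $P(0\con z)^j\le P(0\con jz)$, we may take $C=1$. This contradicts the definition of $\xi$.
\end{proof}

We call a sample from this probability measure a \emph{tilted bridge}. Its height is at least $1$; let $\bar h$ be the mean height. A single edge is a bridge, and so is a long straight path with one step $e_2$ in its middle. Hence the displacements of tilted bridges generate $\Z^2$, and their heights generate $u(\Z^2)$. Let $\varphi(x)=x\cdot e_2-c_0u(x)$, with $c_0\in\R$ chosen so that $\varphi$ of the displacement has mean zero.

\begin{definition}[Gap process]
Start from two vertices, called feet. At each step, hang an independent tilted bridge from the higher foot (from the first foot in case of a tie), and move that foot to the end of the bridge. Let $D_j$ be $\varphi$ of the second foot minus $\varphi$ of the first, after $j$ steps.
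\end{definition}

The process $D$ is a martingale, and Lemma~\ref{l:mart} applies to it. At the first time when both feet have level at most $a$, each foot is the first one on its side with this property.

\subsection{Arches}

An \emph{arch} $\eta$ is a self-avoiding path with a marked highest vertex $x$, its \emph{apex}. Its two \emph{legs} run from $x$ to its ends $y_1,y_2$. Its height is $u(x)-\max_iu(y_i)$, and we put
\[
\theta=\theta(\eta)=e^{\xi(2u(x)-u(y_1)-u(y_2))}.
\]
By the BK inequality, an open arch with given $x,y_1,y_2$ exists with probability at most $1/\theta$.

\begin{definition}
Let $\Lambda$ be a box of side at most a fixed power of $n$. An open arch $\eta$ in $\Lambda$ is \emph{tame} if the following hold, where $C_0$ is a large constant.
\begin{itemize}
\item[(T1)] Every open path in $\Lambda$ that shares no edge with $\eta$ has diameter less than $\rho$.
\item[(T2)] If $v$ precedes $v'$ on a leg, then $|v-v'|\le C_0(u(v)-u(v'))^++\rho$.
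\item[(T3)] For each integer $b\in[\max_iu(y_i)+1,u(x)]$, if $y_1$ and $y_2$ lie in distinct clusters of $E_{(-\infty,b)}$, then both clusters are regular.
\end{itemize}
\end{definition}

For a tame arch with cluster $\cC$, properties (T1) and (T2) give a fourth one.
\begin{itemize}
\item[(T4)] Each vertex $v$ of $\cC$ is within distance $\rho$ of $\eta$, and is joined in $\cC$ to $y_1$ or $y_2$ by a path that stays below level $u(v)+C\rho$.
\end{itemize}

\begin{lemma}\label{l:tame}
The probability that $\Lambda$ contains an open arch with given $x,y_1,y_2$ that is not tame is at most $e^{-c\rho}/\theta$.
\end{lemma}

\begin{proof}
Union bounds over vertices and over $b$ cost a power of $n$, which $e^{-c\rho}$ absorbs. For (T1), use the BK inequality. For (T2), split the leg at $v$ and $v'$. The BK inequality gives the bound $\theta^{-1}e^{\xi(u(v)-u(v'))-c|v-v'|}$, which suffices if $C_0\ge\xi/c$.

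For (T3), the two connections from $x$ down to level $b$ have probability at most $n^Ce^{-2\xi(u(x)-b)}$, independently of the edges below $b$. Apply Lemma~\ref{l:renew}(i) to the irregular cluster. Given that cluster, the other one uses unexplored edges, and \eqref{e:xi} applies to it.
\end{proof}

An arch is \emph{pinched} if its legs come within distance $g^{11}$ of each other at some level below $u(x)-n/8$. The next lemma expresses the repulsion between the legs.

\begin{lemma}\label{l:rep}
Let $P_y$ be the probability that there is an open arch with apex $0$ and ends $y=(y_1,y_2)$, and $P'_y$ the probability that there is a pinched one. Then
\[
\sum_{y:\ |u(y_1)+n|,\,|u(y_2)+n|\le5g}\theta\,\bigl(P_y+|y_1-y_2|P'_y\bigr)\le g^Cn^{-1/2}.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{p:perc}(ii), we may instead require leg $i$ to be open in the $i$th of two independent configurations, keeping all the geometric conditions on the arch. Let $A_i$ be the cluster of $0$ in configuration $i$. The terms with $|y_i|>n^2$, and the events on which some $A_i$ is not regular, contribute $O(e^{-c\rho})$.

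Cut a regular $A_i$ at its highest cut point $z_i$ of negative level, and at its highest cut point $z_i'$ of level at most $-n+6g$. Then $|z_i|\le2\rho$ and $|y_i-z_i'|\le g^2$. The top parts have total weight at most $e^{\xi u(z_i)}$. The bottom parts containing $y_i$ have total weight at most $e^{-\xi(u(z_i')-u(y_i))}$. After multiplication by $\theta$, the middle parts therefore have the law of the gap process from $(z_1,z_2)$, stopped at the first time $N\le Cn$ when both feet have level at most $-n+6g$. The choices of $z_i$ and $y_i-z'_i$ cost a factor $g^C$.

Regularity gives $N\ge n/g$. It also shows that the points of $A_i$ at a level $a\in[-n+6g,0)$ lie within $C\rho$ of the $i$th foot, taken at the first time when both feet have level at most $a$. Two disjoint curves crossing a strip keep their order. So $D$ cannot take both a value above $C\rho$ and a value below $-C\rho$. By symmetry, suppose that $D_j\ge-C\rho$ for $j\le N$. By Lemma~\ref{l:mart}(i), the probability that this holds for the first $n/g$ steps is at most $g^Cn^{-1/2}$. This bounds the sum of $\theta P_y$.

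If the arch is pinched, then also $D_j\le g^{12}$ for some $j\in[n/g,N]$. Apply Lemma~\ref{l:mart}(ii) from the first such $j$. The conditional expectation of $|D_N|$, on the event that $D$ stays above $-C\rho$, is at most $g^{13}$. Since $|y_1-y_2|\le C(|D_N|+g^2)$, the lemma follows.
\end{proof}

\section{Traps}\label{s:traps}

A trap will be built from a head and two tails. The head determines the width of the trap and the mass it holds. The tails determine how fast it leaks. For a primal vertex $v$, let $\pi(v)$ be the sum of the conductances of the open primal edges at $v$.

\subsection{Tails}

A tail $A$ at $z$ is \emph{short} if $\hgt(A)\le5g$ and $\diam A\le g^2$. Let $y$ be its lowest vertex; ties are always broken by the second coordinate. The ray $z+\R_+e_1$, a self-avoiding path in $A$ from $z$ to $y$, and the ray $y-\R_+e_1$ cut the plane in two. Let $\chi$ be the indicator of one side, and let
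\[
Q_z=\{v\text{ primal}:\ -10g\le u(v)-u(z)<-\tfrac12,\ |v-z|\le g^8\}.
\]
For a short tail, the values of $\chi$ outside $Q_z$ do not depend on the path.

\begin{definition}
The \emph{conductance} $\kappa(A)$ of a short tail is the minimum of $\sum\beta^{u(e)}(df(e))^2$ over functions $f$ equal to $\chi$ outside $Q_z$. The sum is over the open primal edges with an endpoint in $Q_z$. We put
\[
\Psi_g(\lambda)=\sum_{A\text{ short tail at }0}w(A)\,E\bigl[e^{-\lambda\kappa(A)}\bigm|A\text{ is a cluster of }E_{(-\infty,0)}\bigr].
\]
\end{definition}

The primal edges crossing $\partial A$ below level $u(z)$ are open. They contain a path that goes around $A$ from one side to the other. Hence
\begin{equation}\label{e:kappa}
1/\kappa(A)\le\sum_{e\in\partial A}\beta^{-u(e)}.
\end{equation}

\begin{proposition}\label{p:tails}
We have $\Psi_g(\lambda)\le C\lambda^{-\gamma/2}$ for all $\lambda>0$. There is a positive bounded Lipschitz function $\psi$ such that, as $g\to\infty$,
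\[
\lambda^{\gamma/2}\Psi_g(\lambda)-\psi(\log\lambda)\to0\qquad\text{uniformly in }\beta^{3g}\le\lambda\le\beta^{9g/2}.
\]
The function $\psi$ is constant for an irrational direction and has period $\delta\log\beta$ otherwise.
\end{proposition}

\begin{proof}
Hang an irreducible tail $A_0$ from $0$, with weight $w(A_0)$. Stack independent tilted bridges $B_1,B_2,\ldots$ on top of it, to obtain an infinite cluster $A_\infty$. Sample the edges outside $A_\infty\cup\partial A_\infty$ independently. Write $\mathbf E$ for integration against the resulting finite measure. Let $A_i$ be the tail formed by $A_0,B_1,\ldots,B_i$, and let $S_i$ be the level of its top. Then
\[
\Psi_g(\lambda)=\sum_{i\ge0}\mathbf E\bigl[e^{-\xi S_i}\exp\bigl(-\lambda\beta^{-S_i}\kappa(A_i)\bigr);\ A_i\text{ short}\bigr].
\]

Put $\mathcal R=\sum_{e\in\partial A_\infty}\beta^{-u(e)}$. It is at most $C|A_0|\beta^{\hgt(A_0)}+C\sum_i|B_i|\beta^{-i}$. Since $\beta^{\gamma/2}=e^\xi$, Lemma~\ref{l:renew} gives $\mathbf E\mathcal R^{\gamma/2}<\infty$. Put also
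\[
\Sigma(\lambda,\kappa)=\sum_{i\ge0}(\lambda\beta^{-S_i})^{\gamma/2}\exp(-\lambda\beta^{-S_i}\kappa).
\]
As $S_{i+1}-S_i\ge1$, we have $\Sigma\le C\kappa^{-\gamma/2}$ and $|\partial_\kappa\Sigma|\le C\kappa^{-1-\gamma/2}$. Together with \eqref{e:kappa}, this proves the first claim.

Define $\chi$ for $A_\infty$ using a path chosen separately in each piece. Let $\kappa^j$ be the least energy, summed over all open primal edges, of a function equal to $\chi$ outside the ball of radius $j$ about $0$. Then $\kappa^j$ decreases to a limit $\kappa^\infty\ge1/\mathcal R$. By dominated convergence,
\begin{equation}\label{e:unif}
\sup_\lambda\mathbf E\,|\Sigma(\lambda,\kappa^j)-\Sigma(\lambda,\kappa^\infty)|\to0\qquad(j\to\infty).
\end{equation}

If $A_i$ is short, then $\kappa(A_i)\ge\kappa^\infty-C\beta^{S_i-10g}$; the error comes from the edges crossing the lower ray below $Q_z$. If also $i>3j$ and $g$ is large, then $\kappa(A_i)\le\kappa^j$. The tails that are not short have total weight at most $g^Ce^{-5\xi g}=o(\lambda^{-\gamma/2})$. For fixed $j$, the terms $i\le3j$ of $\mathbf E\Sigma$ vanish as $\lambda\to\infty$. So, up to $o(1)$, $\lambda^{\gamma/2}\Psi_g(\lambda)$ lies between $\mathbf E\Sigma(\lambda,\kappa^j)$ and $\mathbf E\Sigma(\lambda,\kappa^\infty)$.

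The pair $(\kappa^j,S_{3j})$ is independent of the later increments of $S$. Apply the key renewal theorem \cite[Chapter XI]{Fe} to these increments, and then use \eqref{e:unif}. This proves the second claim, with
\[
\psi=\frac{\Gamma(\gamma/2)}{\bar h\log\beta}\,\mathbf E(\kappa^\infty)^{-\gamma/2}
\]
in the irrational case, and in the rational case with
\begin{equation}\label{e:psi}
e^{-\gamma x/2}\psi(x)=\frac{\delta}{\bar h}\sum_{j\in\Z}e^{-\xi j\delta}\,\mathbf E\exp(-e^x\beta^{-j\delta}\kappa^\infty).\qedhere
\end{equation}
\end{proof}

\subsection{Heads}

For a dual walk $\eta$ and a primal vertex $v$, let $I_\eta(v)\in\{0,1\}$ be the parity of the number of edges of $\eta$ that cross the ray $v+\R_+e_1$. If $\eta$ is closed, then $I_\eta$ vanishes on its unbounded face. If $\eta$ is an arch, then $I_\eta$ changes only across $\eta$ and across the rays $y_i-\R_+e_1$. It is the indicator of the region under the arch.

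\begin{definition}
An \emph{$n$-head} is a finite connected edge set $H$ with highest vertex $0$ and two marked vertices $z_1,z_2$, its feet, such that the following hold.
\begin{itemize}
\item[(H1)] $\diam H\le n^2$, and $H$ contains an arch $\eta$ from $z_1$ to $z_2$ whose apex has level at least $-r^2$.
\item[(H2)] $u(z_i)\le-n$ for $i=1,2$, and $D(H):=\varphi(z_2-z_1)\ge g^9$.
\item[(H3)] Each edge of $H$ of level at most $-n+3$ is within distance $r^2$ of $z_1$ or $z_2$. The set $H_i$ of those near $z_i$ has no cut point of level at most $-n$, and its only edge of level at most $u(z_i)+1$ is $[z_i,z_i+e_1]$.
\end{itemize}
The weight $w(H)$ is $w_\R(H)$ with the edges at $z_i$ of level less than $u(z_i)$ left out of $\partial H$.
\end{definition}

The \emph{mass} $M$ of $H$ is the sum of $\pi(v)$ over the primal vertices $v$ with $u(v)\ge-n/2$ and $I_\eta(v)=1$ that are surrounded neither by a circuit of $H$ nor by an open circuit of diameter at most $\sqrt n$. It does not depend on the choice of $\eta$. Given $H$, it depends only on edges above level $-2n/3$. We write $E_H$ for expectation given that $H$ is a cluster, and define a measure on $\R$ by
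\[
\nu_n(F)=\sum_{H\ n\text{-head}}\tilde w(H)D(H)\,E_H[M^\gamma F(\log M)],\qquad\tilde w(H)=w(H)e^{-\xi(u(z_1)+u(z_2))}.
\]
Terms with $M=0$ are zero. The next proposition contains the cancellation described in the Introduction.

\begin{proposition}\label{p:heads}
As $n\to\infty$, $\nu_n$ converges in the bounded Lipschitz norm to a finite nonzero measure $\nu$.
\end{proposition}

\begin{proof}
\emph{Step 1: negligible heads.} Fix in each head an arch $\eta$ as in (H1), with apex $x$. Call $H$ \emph{bad} if $\eta$ is pinched, or if it is not tame in the configuration whose open edges are those of $H$. We always have $M\le n^C\beta^{u(x)}$. If $\eta$ is tame, then $M\le C\rho^2\beta^{u(x)}$ and $|x|\le C\rho$, by (T2) and (T4). Also $w(H)\le CP(H\text{ is a cluster})$. Lemmas~\ref{l:tame} and \ref{l:rep} therefore give
\begin{equation}\label{e:small}
\sum_H\tilde w(H)E_HM^\gamma+\sum_{H\text{ bad}}\tilde w(H)D(H)E_HM^\gamma\le g^Cn^{-1/2}.
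\end{equation}

\emph{Step 2: extensions.} Let $n'\in[2n,4n]$, and let $\rho',g'$ be the scales for $n'$. Run the gap process from the feet of an $n$-head $H$ until the first time $N$ when both feet have level at most $-n'$. \emph{Accept} the run if all its bridges have diameter at most $\rho'$ and $D_j\ge g'^{10}$ for $0\le j\le N$. By Lemmas~\ref{l:renew}(ii) and \ref{l:mart}(ii),
\begin{equation}\label{e:harm}
E[D_N;\text{ accepted}]=D(H)+O(g^{10}).
\end{equation}

Let $H'$ be the union of $H$ and the bridges of an accepted run. Its edges of level at most $-n+3$ form two sides, side $i$ consisting of $H_i$ and the bridges below $z_i$. The lower bound on the gap keeps the sides at distance more than $g$ from each other. Hence $H'$ is an $n'$-head, and $\tilde w(H')$ is $\tilde w(H)$ times the probability of the run. Moreover $H'$ determines $H$ and the run, because $z_i$ is the highest cut point of side $i$ with level at most $-n$.

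Conversely, let $H'$ be an $n'$-head that is not bad, and let $b=\lceil-n+g\rceil$. By (T4) and the absence of pinching, its feet lie in distinct clusters of $E_{(-\infty,b)}$, and these clusters contain all its edges of level at most $-n+3$. They are regular by (T3). Cut each at its highest cut point of level at most $-n$. The part above the cuts is an $n$-head. The two bridges below form a run with $|D_j|\ge cg'^{11}$ and steps $O(\rho')$. The sign of $D_j$ is thus constant, and the run is accepted. So $H'$ is an extension.

\emph{Step 3: convergence.} Given an extension $H'$, the mass of $H$ has the same law as under $E_H$. It differs from the mass of $H'$ by at most $n^C\beta^{-n/2}$, unless there is an open circuit disjoint from $H'$, of diameter more than $\sqrt n$, within distance $Cn^2$ of the origin. This exception has conditional probability at most $e^{-c\sqrt n}$. By (H1) and the BK inequality, $\sum_H\tilde w(H)D(H)\le e^{Cr^2}$, and likewise for $n'$. So exchanging the two masses changes $\nu_{n'}(F)$ by $O(e^{-c\sqrt n})$, uniformly over functions $F$ with $|F|\le1$ and Lipschitz constant at most $1$. With \eqref{e:small} and \eqref{e:harm}, we obtain
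\[
|\nu_{n'}(F)-\nu_n(F)|\le n^{-1/3}.
\]
These errors are summable along geometric sequences. Hence $(\nu_n)$ is Cauchy, and it converges to a finite measure.

\emph{Step 4: the limit is not zero.} Take a large $n_0$. Let $H$ be an $n_0$-head that is a simple path, made of two straight legs joined at the top, with $D_0=D(H)$ of order $n_0$. Extend it successively to the scales $n_i=2^in_0$; this is a single run of the gap process.

An accepted run makes at least $cn_i(\log n_i)^{-3}$ steps to reach scale $n_i$, for $i\ge1$. By Lemma~\ref{l:mart}(i), it gets there with probability at most $D_0n_i^{-1/3}$. By \eqref{e:harm}, at every scale
\[
E[D;\text{ accepted so far}]\ge D_0-C(\log n_0)^{50}-CD_0\sum_{i\ge1}(\log n_i)^{50}n_i^{-1/3}\ge D_0/2 .
\]
Fix a primal vertex $v$ under the arch $H$ and near its top, which is an endpoint of an edge crossing $H$. A circuit disjoint from $H$ that surrounds $v$ must surround all of $H$. So $v$ contributes to the mass of every extension, and $M\ge\pi(v)\ge\beta^{u(v)-1/2}$. Thus $\nu_{n_i}(\R)$ is bounded below, by a positive constant that does not depend on $\beta$.
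\end{proof}

\subsection{Bells}

\begin{definition}
A \emph{bell} is a translate of a set $H\cup A_1\cup A_2$, where $H$ is an $n$-head and $A_i$ is a short tail at $z_i$.
\end{definition}

A bell determines its head and tails, by (H2) and (H3). It is a cluster with probability $w(H)w(A_1)w(A_2)$. Given this event, the variables $M$, $\kappa(A_1)$ and $\kappa(A_2)$ depend on disjoint sets of edges and have the laws used above. The ratio
\[
W=\frac{M}{\kappa(A_1)+\kappa(A_2)}
\]
is invariant under translation. It will approximate the mean delay caused by the bell.

From now on we relate $t$, $h$ and $n$ by
\[
t=\beta^h,\qquad h=n+4g .
\]
Summing over the bells with highest vertex $0$, put
\[
Z(t)=\sum w(H)w(A_1)w(A_2)D(H)\,E[e^{-t/W}\mid H,A_1,A_2]
=\sum_Hw(H)D(H)\,E_H\prod_{i=1}^2\Psi_g\bigl(t\beta^{u(z_i)}/M\bigr).
\]
Here $t\beta^{u(z_i)}=\beta^{4g+O(r^2)}$, the measures $\nu_n$ are asymptotically tight, and $u(z_i)\log\beta$ is a period of $\psi$. Propositions~\ref{p:tails} and \ref{p:heads} give
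\begin{equation}\label{e:Z}
t^\gamma Z(t)=\int\psi(\log t-v)^2\,\nu(dv)+o(1).
\end{equation}

\section{The walk near a trap}\label{s:walk}

We return to the original coordinates. We follow the walk up to its exit time $T$ from a box $\Lambda$ centred at the origin, so we may declare all primal edges with no endpoint in $\Lambda$ to be open. Let $K_\infty$ be the infinite cluster of this modified environment, and let $R(v)$ be the effective resistance from $v$ to $\Lambda^c$. Put $\mathfrak t=\sum_{v\in K_\infty\cap\Lambda}\pi(v)R(v)$. By \eqref{e:green} and the Markov property,
\begin{equation}\label{e:exit}
P^\omega_y(T>t)\le Ce^{-ct/\mathfrak t}\qquad(y\in K_\infty).
\end{equation}

We use duality in the following form. Close some further primal edges, all below the level of a vertex $v\in K_\infty$. If the cluster of $v$ becomes finite, then a dual circuit surrounds it. The newly closed edges cut this circuit into open \emph{arcs}, and $I_\zeta(v)=1$ for at least one arc $\zeta$.

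\subsection{A rough bound}

Let $k_*\ge0$ be the largest height of an open arch.

\begin{lemma}\label{l:rough}
We have $\mathfrak t\le C|\Lambda|^2\beta^{k_*}$. There is $K_0$ such that $\Pb(\tau_2>t)\le(\log t)^{K_0}t^{-\gamma}$ for large $t$.
\end{lemma}

\begin{proof}
Close the edges of level at most $u(v)-k_*-1$. The cluster of $v\in K_\infty$ remains infinite, since otherwise some arc would be an arch higher than $k_*$. So $\pi(v)R(v)\le C|\Lambda|\beta^{k_*}$.

For the second claim, take $\Lambda$ of radius $h^{24}$. By Proposition~\ref{p:reg}, $\Pb(\tau_2>T)\le Ce^{-ch^2}$. The BK inequality gives $P(k_*\ge k)\le C|\Lambda|^3\beta^{-\gamma k}$. Now integrate \eqref{e:exit}.
\end{proof}

\subsection{Good environments}

Fix a large constant $K>3K_0$, and put $L=h^K$ and $\Lambda=[-L^2,L^2]^2$. Call an arch \emph{high} if its height is at least $h-r$. By the BK inequality,
\begin{equation}\label{e:high}
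P(\text{there is a high open arch})\le e^{Cr}t^{-\gamma}.
\end{equation}

Let $\mathcal B$ be the smallest of the boxes of Proposition~\ref{p:FH} whose top side has level at least $10g$. Its diameter is $O(g^6)$. Call a primal vertex $v$ \emph{unsound} if it is joined to the outside of $v+\mathcal B$, and the walk from $v$ leaves this box elsewhere than through the top with probability more than $e^{-\rho}$. This event depends only on the edges meeting the box. By Propositions~\ref{p:perc}(i) and \ref{p:FH}, it has probability at most $e^{-cg}$.

The environment is \emph{good} if every high open arch is tame and meets the box of every unsound vertex of $\Lambda$. Here (T3) and soundness refer to the unmodified environment; we use them only far from the boundary of $\Lambda$. An arch avoiding a box is independent of that box. So Lemma~\ref{l:tame} and \eqref{e:high} give
\begin{equation}\label{e:good}
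P(\text{not good})\le e^{-c\rho}t^{-\gamma}.
\end{equation}

\emph{In the rest of this section the environment is good and contains a high open arch.} Choose an open arch $\eta$ of height $k_*$, with apex $x$, ends $y_1,y_2$ and cluster $\cC$. Let $\bar u$ be the highest level of $\cC$, and put $s=\bar u-h$. Apply (T1) to $\eta$ with each leg stopped when it first descends by $h-r$. Together with (T2), this shows that
\[
u(x)=\bar u+O(\rho),\qquad u(y_i)=s+O(\rho),\qquad\cC\text{ lies above level }s-C\rho .
\]
All other dual clusters have diameter less than $\rho$. If $\cC$ is a bell, then the ends of $\eta$ lie in different tails. In that case we reroute $\eta$ inside the tails so that it ends at their lowest vertices; this does not decrease its height. Put
\[
I=I_\eta,\qquad\cT=\{v:I(v)=1,\ u(v)\ge s-g\},\qquad\cT'=\{v\in\cT\cap K_\infty:u(v)\ge\bar u-n/2\}.
\]
The open edges leaving $\cT$ have level at most $s+C\rho$ and total conductance at most $\beta^{s+C\rho}$. Here and below, powers of $n$ are absorbed in $\beta^{C\rho}$.

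\begin{lemma}\label{l:paths}
Let $v,v'\in K_\infty$.
\begin{itemize}
\item[(i)] There is an open path from $v$ to infinity above level $\min(u(v),s)-C\rho$. If $v\notin\cT$, there is one above level $u(v)-C\rho$.
\item[(ii)] If $v,v'\in\cT$ have level at least $s+g$, then they are joined by an open path in $\cT$ above level $\min(u(v),u(v'))-C\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
Close all edges of level at most $a$, and let $U_a=\{v\in K_\infty:u(v)\ge a+C_1\rho\}$ with $C_1$ large. We claim that for each dual circuit $\zeta$ of the new configuration, $I_\zeta$ equals $0$ or $I$ on $U_a$, and that it equals $0$ if $a\le s-C_1\rho$.

A circuit that was already open has $I_\zeta=0$ on $K_\infty$. By additivity modulo $2$, it remains to consider an arc $\zeta$ with both ends at level at most $a+1/2$. If the arc is not in $\cC$, it is too small to reach the levels of $U_a$. This is the only possibility when $a\le s-C_1\rho$. If the arc is in $\cC$, use (T4) to join each of its ends to $y_1$ or $y_2$ below the levels of $U_a$. We get an open walk that is closed, or that becomes closed when $\eta$ is added. This proves the claim.

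For (i), take $a=\min(u(v),s)-C_1\rho$, or $a=u(v)-C_1\rho$ if $v\notin\cT$. By the claim, no circuit surrounds $v$. For (ii), take $a=\min(u(v),u(v'))-C_1\rho$. The clusters of $v$ and $v'$ then lie in $\cT$ and are finite. By the claim, no circuit surrounds exactly one of them, so they coincide.
\end{proof}

Part (i) gives
\begin{equation}\label{e:rest}
\sum_{v\in(K_\infty\cap\Lambda)\setminus\cT'}\pi(v)R(v)\le\beta^{h-n/2+C\rho}\le t^{2/3}.
\end{equation}
So only the number $S$ of visits to $\cT'$ before time $T$ matters. We first improve Lemma~\ref{l:rough}, replacing its power of $n$ by a power of $\log n$.

\begin{lemma}\label{l:sharp}
For all $y\in K_\infty$, $P^\omega_y(T>t/2)\le g^Ct^{-\gamma}\theta(\eta)$.
\end{lemma}

\begin{proof}
Since $\theta(\eta)\ge\beta^{\gamma k_*}$, it suffices by \eqref{e:exit} to show that $\mathfrak t\le g^C\beta^{k_*}$. By Lemma~\ref{l:paths}(i), the vertices that are outside $\cT$ or below level $\bar u-g$ contribute at most $\beta^{h-g+C\rho}\le\beta^{k_*}$. By (T2), there are $O(g^2)$ other vertices. Let $v$ be one of them, and put $a=u(v)-k_*-1$.

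Close the primal edges crossing $\partial\cC$ that have level at most $a$. Close also the primal edges not crossing $\partial\cC$ that have level at most $a+r$. Suppose that the cluster of $v$ becomes finite. An arc $\zeta$ with $I_\zeta(v)=1$ is long, so it lies in $\cC$. The newly closed edges at its ends then cross $\partial\cC$, and have level at most $a$. Thus $\zeta$ is an arch higher than $k_*$, which is impossible.

So a path from $v$ to $\Lambda^c$ remains open. By (T2) and (T4), $\partial\cC$ has $O(\rho^2)$ edges in each unit interval of levels. The resistance of the path is therefore at most $C\rho^2\beta^{-a}+C|\Lambda|\beta^{-a-r}$. Hence $\pi(v)R(v)\le C\rho^2\beta^{k_*}$.
\end{proof}

\subsection{Entering and leaving}

Fix $x_*\in\cT'$, if this set is not empty. The first lemma says that the walk notices the trap when it arrives under the arch, and otherwise does not.

\begin{lemma}\label{l:enter}
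Let $v\in K_\infty\cap\frac34\Lambda$. Suppose either that $u(v)\ge s+g$, or that $u(v)\ge s-9g$ and $|v-y_i|\ge g^7$ for $i=1,2$. Then the following holds with $P^\omega_v$-probability $1-O(e^{-\rho})$. If $I(v)=0$, the walk avoids $\cT'$ until time $T$. If $I(v)=1$ and $\cT'\ne\emptyset$, it hits $x_*$ before time $T$.
\end{lemma}

\begin{proof}
Let $u(v)\ge s+g$. Stop the walk on $\Lambda^c$ if $I(v)=0$, and on $\Lambda^c\cup\{x_*\}$ if $I(v)=1$; in the second case $\cT\subset\Lambda$. By Lemma~\ref{l:paths}, the resistance from $v$ to the stopping set is at most $\beta^{-s-g+C\rho}$. By \eqref{e:green}, the expected number of crossings of the edges leaving $\cT$ is at most $\beta^{-g+C\rho}$. This proves the claim for such $v$.

Now let $u(v)<s+g$. By (T2), the box $v+\mathcal B$ is far from $\eta$ and from the two rays below its ends. So $v$ is sound, and $I$ is constant on the box and its boundary. With probability at least $1-e^{-\rho}$, the walk leaves the box at a level of at least $s+g$, and the first case applies.
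\end{proof}

\begin{lemma}\label{l:leave}
Suppose that $\cC$ meets $\frac23\Lambda$.
\begin{itemize}
\item[(i)] If $|y_1-y_2|>g^{10}$, then $\cC$ is a bell.
\item[(ii)] If $\cC$ is a bell, then $P^\omega_v(S>t')=e^{-t'/W}+O(e^{-\rho})$, uniformly in $v\in\cT'$ and $t'\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $b=\lceil s+6g\rceil$. The vertices of $\cC$ below level $b+1$ lie within $Cg$ of $y_1$ or $y_2$. So $y_1$ and $y_2$ lie in distinct clusters of $E_{(-\infty,b)}$. These are regular by (T3), and by (T4) they contain all edges of $\cC$ below level $s+5g$. Cut each at its highest cut point of level at most $\bar u-n=s+4g$. The lower parts are short tails. By (T2) and (T4), the upper part is a translated $n$-head.

(ii) We compute $M$ and $\kappa_i=\kappa(A_i)$ with the bell in its actual position. An open dual circuit either lies in the head or has diameter at most $g^2$. Hence $M=\pi(\cT')$. We first show that
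\begin{equation}\label{e:parallel}
1/R(x_*)=(\kappa_1+\kappa_2)(1+O(e^{-\rho})).
\end{equation}

On $Q_{z_i}$ and its neighbours, $I$ equals the function $\chi$ for $A_i$, or $1-\chi$. Consider the function that equals the corresponding minimizer in each $Q_{z_i}$, and equals $I\cdot\mathbf 1_{\{u\ge s-7g\}}$ elsewhere. Dirichlet's principle gives $1/R(x_*)\le\kappa_1+\kappa_2+\beta^{s-5g}$.

For the converse, let $f(v)$ be the probability of hitting $x_*$ before time $T$, starting from $v\in K_\infty$. Its energy is $1/R(x_*)$. By Lemma~\ref{l:enter}, $|f-I|\le\varepsilon=Ce^{-\rho}$ at the vertices of $K_\infty$ just outside the top and the sides of $Q_{z_i}$. Truncate $(f-\varepsilon)/(1-2\varepsilon)$ to $[0,1]$. The result equals $I$ at these vertices, and its energy is at most $(1-2\varepsilon)^{-2}/R(x_*)$.

Extend this function by $0$ on the finite clusters contained in $Q_{z_i}$, and by $I$ on the other finite clusters. Reset it to $I$ below $Q_{z_i}$. A finite cluster on which $I$ is not constant crosses one of the two rays, so it is surrounded by a circuit outside $\cC$ and has diameter less than $\rho$. All the added energy therefore sits near the bottom of $Q_{z_i}$, and is at most $\beta^{s-5g}$. We now have admissible functions for $\kappa_1$ and $\kappa_2$. Since $\kappa_i\ge\beta^{s-C\rho}$ by \eqref{e:kappa}, this proves \eqref{e:parallel}.

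By Lemma~\ref{l:paths}(ii), the resistance between two vertices of $\cT'$ is at most $\beta^{-s-h/2+C\rho}$, whereas $R(x_*)\ge\beta^{-s-C\rho}$. So \eqref{e:green} and \eqref{e:parallel} give
\[
E^\omega_vS=W(1+O(e^{-\rho}))\quad\text{for all }v\in\cT',\qquad\text{and}\qquad W\ge t^{1/3}.
\]
A nearly constant mean forces a nearly exponential law; compare \cite{Al}. Indeed, by the Markov property at the $(j+1)$st visit to $\cT'$, we have $E^\omega_v(S-j)^+=W_jP^\omega_v(S>j)$ with $W_j=W(1+O(e^{-\rho}))$. Hence $E^\omega_v(S-j-1)^+=(1-1/W_j)E^\omega_v(S-j)^+$, and
\[
P^\omega_v(S>j)=\frac{W_0}{W_j}\prod_{i<j}\Bigl(1-\frac1{W_i}\Bigr)=e^{-j/W}+O(e^{-\rho}).\qedhere
\]
\end{proof}

\section{Proofs of the theorems}\label{s:proofs}

\subsection{The tail of the regeneration time}\label{ss:tail}

We keep the notation of Section~\ref{s:walk}. Let $T^-$ be the time spent before $T$ at levels in $(2h,L-2h]$, and let $T^+$ be the time spent before $T$ at levels at most $L$.

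\begin{lemma}\label{l:main}
As $t\to\infty$,
\[
\Pb(T^->t)\le LZ(t)+o(Lt^{-\gamma}),\qquad\Pb(T^+>t+t^{3/4})\ge LZ(t)-o(Lt^{-\gamma}).
\]
\end{lemma}

Before proving the lemma, we deduce the tail from it.

\begin{proof}[Proof of Theorem~\ref{t:tail}(i) and (ii)]
Put $G(t)=\Pb(\tau_2-\tau_1>t)$, $j_0=\lceil L^{2/3}\rceil$ and $j_\pm=\lfloor L/\mu\rfloor\pm j_0$. Use Proposition~\ref{p:reg}, truncate the displacements of the blocks at $L^{1/10}$, and apply Hoeffding's inequality. If $K$ is large, then with $\Pb$-probability at least $1-e^{-h^2}$,
\begin{equation}\label{e:blocks}
\begin{gathered}
X\text{ passes level }L\text{ by time }\tau_{j_+}\text{ and stays in }\tfrac12\Lambda\text{ until that time},\\
\tau_{j_-}-\tau_{j_0}\le T^-\le T^+\le\tau_{j_+}.
\end{gathered}
\end{equation}

The blocks are independent, so
\[
\Pb(T^->t)\ge(j_--j_0)G(t)-CL^2G(t)^2-e^{-h^2}.
\]
If $\tau_{j_+}>t+t^{3/4}$, then either some block lasts longer than $t$, or two blocks last longer than $t^{3/4}/j_+$. By Lemma~\ref{l:rough}, the second event has probability $o(t^{-\gamma})$. Thus
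\[
\Pb(T^+>t+t^{3/4})\le j_+G(t)+\Pb(\tau_1>t)+o(t^{-\gamma}).
\]
Since $K>3K_0$, both $j_0G(t)$ and $\Pb(\tau_1>t)$ are $o(Lt^{-\gamma})$. Lemma~\ref{l:main} now gives $G(t)=\mu Z(t)+o(t^{-\gamma})$. By \eqref{e:Z}, the assertions hold with
\begin{equation}\label{e:Phi}
\Phi(x)=\mu\int\psi(x-v)^2\,\nu(dv).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:main}]
We average over the unconditioned environment, and write $p_\infty$ for the percolation probability. The event that $0\in K_\infty$ in the modified environment differs from the original conditioning event by a probability of at most $e^{-cL^2}$.

For an integer $a$, let $Y_a$ be the position of the walk when its level is first at least $a$. We leave $Y_a$ undefined if this does not happen before the walk leaves $\frac12\Lambda$. The law of $Y_a$ given the environment depends only on the edges of level less than $a+1/2$. By \eqref{e:blocks}, $Y_a$ is defined with probability $p_\infty+o(1)$, uniformly in $h/2\le a\le L$.

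For a dual cluster with highest level $\bar u$, put $a=\lfloor\bar u-h-8g\rfloor$. A bell \emph{catches} the walk if $Y_a$ is defined and $z_1\cdot e_2<Y_a\cdot e_2<z_2\cdot e_2$. Let $\Xi$ be the sum of $e^{-t/W}$ over the dual clusters that are bells, catch the walk, and have $\bar u\in(2h,L]$.

\emph{The mean of $\Xi$.} The event that a given bell is a cluster, and the variable $W$, depend only on edges above level $\bar u-h-7g$. They are thus independent of $Y_a$. For given $a$, a bell has exactly one translate for each value of the second coordinate of its highest vertex. When $Y_a$ is defined, the number of these translates that catch the walk is
\[
(z_2-z_1)\cdot e_2=D(H)+O(r^2)=D(H)(1+o(1)).
\]
Summing over $a$, we get
\begin{equation}\label{e:Xi}
E\,\Xi=(1+o(1))\,p_\infty LZ(t).
\end{equation}

\emph{Environments that can be ignored.} Since $\Xi\le n^C$, the environments that are not good are negligible, by \eqref{e:good}. Suppose that there is no high open arch. Then $\mathfrak t\le t\beta^{-r/2}$, by Lemma~\ref{l:rough}. Also $W\le t\beta^{-r/2}$ for each bell in $\Xi$: consider an arch joining the lowest vertices of its tails, and use \eqref{e:kappa}. So $\Xi$ and the probability in \eqref{e:exit} are at most $n^C\exp(-c\beta^{r/2})=o(t^{-\gamma})$.

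\emph{Good environments with a high arch.} By \eqref{e:high}, errors $O(e^{-\rho})$ in the quenched probabilities are negligible. By \eqref{e:rest}, the time spent outside $\cT'$ exceeds $t^{3/4}$ with probability at most $t^{-1/12}$, provided $0\in K_\infty$.

If $\bar u\notin(2h,L]$, then $\Xi=0$ and $T^-$ counts no visit to $\cT'$, so there is nothing more to show. Let $\bar u\in(2h,L]$. Then $T^+\ge S$. By \eqref{e:blocks}, we may suppose that $Y=Y_a$ is defined. This implies $0\in K_\infty$, because the origin lies below $\cC$ and all other dual clusters are small. The walk does not visit $\cT'$ before it reaches $Y$.

Suppose first that $|Y-y_i|>g^{11}$ for $i=1,2$. Then $I(Y)=1$ exactly when the second coordinate of $Y$ lies between those of $y_1$ and $y_2$. If $I(Y)=0$, then $\Xi=0$, and by Lemma~\ref{l:enter} we have $S=0$ with probability $1-O(e^{-\rho})$. If $I(Y)=1$, then $|y_1-y_2|>g^{10}$, so $\cC$ is a bell and catches the walk. Lemmas~\ref{l:enter} and \ref{l:leave} then give
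\[
P^\omega_Y(S>t\pm t^{3/4})=e^{-t/W}+O(e^{-\rho})=\Xi+O(e^{-\rho}).
\]
This includes the case $\cT'=\emptyset$, in which $S=W=\Xi=0$.

Suppose next that $|Y-y_i|\le g^{11}$ for some $i$. By Lemmas~\ref{l:sharp} and \ref{l:leave}(ii), both $P^\omega_Y(S>t/2)$ and $\Xi$ are at most $g^Ct^{-\gamma}\theta(\eta)+O(e^{-\rho})$. To average this bound, sum over $a$ and over the apex and the ends of $\eta$. The arch lies above level $a+g$, and the existence of such an open arch is independent of $Y_a$. For given $a$, $y_1-x$ and $y_2-x$, at most $g^C$ choices of $x$ bring an end within $g^{11}$ of $Y_a$. By Lemma~\ref{l:rep}, this case contributes at most
\[
Lg^Ct^{-\gamma}\sum_y\theta P_y\le Lg^Cn^{-1/2}t^{-\gamma}=o(Lt^{-\gamma}).
\]

We have shown that
\[
p_\infty\Pb(T^->t)-o(Lt^{-\gamma})\le E\,\Xi\le p_\infty\Pb(T^+>t+t^{3/4})+o(Lt^{-\gamma}).
\]
The lemma follows from \eqref{e:Xi} and \eqref{e:Z}.
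\end{proof}

\subsection{Oscillations in rational directions}

\begin{proof}[Proof of Theorem~\ref{t:tail}(iii)]
Fix $p$ and a rational direction, and let $\beta\ge4$. The quantities $u,\delta,\xi$, the tilted bridges and the heads do not depend on $\beta$. In this proof, neither do the constants. We show that the nonincreasing function $\widetilde G(x)=e^{-\gamma x}\Phi(x)/\mu$ drops by a fixed amount over an interval of bounded length.

\emph{The heads.} Write $M=\beta^{u_*}M_\beta$, where $u_*\in\frac\delta2\Z$ is the highest level of an edge contributing to $M$. Then $M_\beta\ge1$ is nonincreasing in $\beta$, and $M^\gamma=e^{2\xi u_*}M_\beta^\gamma$. Let $\gamma_2$ and $\nu_n^{(2)}$ be the exponent and the measure for $\beta=2$. Since $\gamma\le\gamma_2/2$, we have $\nu_n(\R)\le\nu_n^{(2)}(\R)$, and the terms with $M_\beta>K'$ contribute at most $K'^{-\gamma_2/2}\nu^{(2)}_n(\R)$ to $\nu_n(\R)$.

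Step 4 of the proof of Proposition~\ref{p:heads} gave $\nu(\R)\ge c$. Take $K'$ large. Then for some $v_0\in\{0,\frac\delta2\log\beta\}$, the measure $\nu$ gives mass at least $c$ to $[v_0,v_0+\log K']$ modulo $\delta\log\beta$. Let $\bar\nu$ be $\nu$ reduced modulo $\delta\log\beta$ to the interval $[v_0,v_0+\delta\log\beta)$.

\emph{The tails.} Let $\widetilde\Psi$ be the nonincreasing function in \eqref{e:psi}. The variable $\mathcal R^{\gamma/2}$ is nonincreasing in $\beta$, by the monotonicity of $\ell^q$-norms. Hence $\psi\le C\,\mathbf E\mathcal R^{\gamma/2}\le C$.

Suppose that $A_0$ is a single edge. The test function $\chi$ gives $\kappa^\infty\le2\beta^{-3/2}$. All edges of $\partial A_\infty$ have level at least $-3/2$, so
\[
1/\kappa^\infty\le\beta^{3/2}\sum_{e\in\partial A_\infty}2^{-u(e)-3/2}.
\]
Thus $\beta^{3/2}\kappa^\infty\in[c,2]$ on a set of measure at least $c$. The term $j=0$ of \eqref{e:psi} now shows that $\widetilde\Psi(x_0)-\widetilde\Psi(x_0+C)\ge c$, where $x_0=\frac32\log\beta$.

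\emph{Conclusion.} By \eqref{e:Phi} and periodicity,
\[
\widetilde G(x)=\int e^{-\gamma v}\widetilde\Psi(x-v)^2\,\bar\nu(dv),
\]
and $e^{-\gamma v}\ge c$ on the support of $\bar\nu$. With $x_1=x_0+v_0$, we get $\widetilde G(x_1)-\widetilde G(x_1+C)\ge c$ and $\widetilde G(x_1)\le C$. If $\Phi$ were constant, this difference would equal $\widetilde G(x_1)(1-e^{-C\gamma})$, which tends to $0$ as $\beta\to\infty$.
\end{proof}

\subsection{Convergence of the walk}

We finally pass from the delays to the walk by inverting the clock, as in \cite[Section 6]{BCCR}. Let $j(n)$ be the number of regeneration times up to time $n$. By Proposition~\ref{p:reg}, almost surely $|X_n-X_{\tau_{j(n)}}|\le(\log n)^C$ for all large $n$. The first block is negligible in all the limits below.

\begin{proof}[Proof of Theorem~\ref{t:sub}]
Collect the delays in the random measure
\[
\frac1n\sum_{j\ge1}(\tau_{j+1}-\tau_j)\,\delta_{j/n^\gamma}.
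\]
Along the stated sequences, Theorem~\ref{t:tail} gives $n^\gamma G(nx)\to x^{-\gamma}\Phi(a+\log x)$. The atoms smaller than $\varepsilon$ have mean mass at most $C\varepsilon^{1-\gamma}$ per unit length. So the distribution function of this measure converges to $V^a$.

The variables $(X_{\tau_{j+1}}-X_{\tau_j})\cdot\mathbf m^\perp$ are i.i.d.\ and centred, with finite variance $\sigma^2$. It is positive because the possible displacements of a block are not all collinear. Their rescaled partial sums converge to $\sigma B$. Any joint limit with the clock is a L\'evy process, and its Gaussian and jump parts are independent. So $B$ and $V^a$ are independent.

Since $V^a$ is strictly increasing and unbounded, inversion is continuous at $V^a$ \cite[Corollary 13.6.4]{Wh}. Thus $n^{-\gamma}j(\lfloor nt\rfloor)$ converges to $(V^a)^{-1}_t$, locally uniformly. Composition, together with $X_{\tau_j}/j\to\mathbf m$, proves the convergence statements.

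Finally, as $y\downarrow0$, $y^{-1}P(V^a_y>1)\to\Phi(a)$. So the law of $(V^a)^{-1}_1$ determines $\Phi(a)$. If $\Phi$ is nonconstant, then $n^{-\gamma}X_n$ has distinct subsequential limits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:crit}]
(i) We have $G(t)=O(1/t)$ and $\int_0^tG\sim\bar\Phi\log t$. The mean duration of a block is infinite, so $\mathbf v=0$. Truncation at $j\log j$ and Chebyshev's inequality give $\tau_j/(j\log j)\to\bar\Phi$ in probability. Hence $j(n)(\log n)/n\to1/\bar\Phi$ in probability.

(ii), (iii) Now $\bar\tau=\E[\tau_2-\tau_1]$ is finite, $\mathbf v=\mathbf m/\bar\tau$, and $j(n)/n\to1/\bar\tau$. The variables $n-\tau_{j(n)}$ are tight. With $j=j(n)$, write
\[
X_{\tau_j}-\tau_j\mathbf v=(X_{\tau_j}-j\mathbf m)-(\tau_j-j\bar\tau)\mathbf v .
\]
The first term is of order $\sqrt n$ and is negligible. In case (ii), $G(t)\sim\bar\Phi t^{-\gamma}$, so $\tau_j-j\bar\tau$ satisfies the functional stable limit theorem with norming $j^{1/\gamma}$. In case (iii), the second moment of $\tau_2-\tau_1$ truncated at $t$ is asymptotic to $2\bar\Phi\log t$, so the functional central limit theorem holds with norming $(\bar\Phi j\log j)^{1/2}$; see \cite[Chapter XVII]{Fe} and \cite[Chapter 4]{Wh}. The limits have no fixed discontinuity, so we may substitute $j=j(n)$.
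\end{proof}

\appendix
\section{Appendix: Percolation, regeneration times and networks}

We gather here the standard facts used above.

\begin{proposition}\label{p:perc}
\begin{itemize}
\item[(i)] The size of the dual cluster of a vertex has an exponential tail. The probability that the primal cluster of a vertex is finite and has diameter at least $k$ is at most $Ce^{-ck}$. Every finite primal cluster is surrounded by an open dual circuit \cite[Chapters 6, 8 and 11]{Gr}.
\item[(ii)] Consider a family of pairs of edge-disjoint paths. The probability that both paths of some pair are open is at most the probability that, for some pair, the first path is open in one configuration and the second is open in an independent copy \cite{BK}.
\end{itemize}
\end{proposition}

Part (ii) is the general form of the BK inequality. In particular, the probability that several connections occur along edge-disjoint paths is at most the product of their probabilities.

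\begin{proposition}[{\cite[Theorem 1.10]{FH}}]\label{p:FH}
Let $f_1=\ell/|\ell|$, and let $f_2$ be a unit vector orthogonal to it. For $k\in\mathbb N$, the $\Pb$-probability that $X$ leaves the box $\{|x\cdot f_1|<k,\ |x\cdot f_2|<k^6\}$ elsewhere than through its top side $\{x\cdot f_1\ge k\}$ is at most $Ce^{-ck}$.
\end{proposition}

We use the regeneration times of \cite[Section 2]{Sz}. A \emph{candidate} is a time at which the walk has just made two steps $e_1$ from a record of its level, with at most two prescribed edges open. After a candidate, and until it first descends below the level of the candidate, the walk has a fixed law, independent of the past. This law has a bounded density with respect to the averaged law in the unconditioned environment, and under it the descent never occurs with positive probability. The regeneration times are successive candidates with no descent. They cut the trajectory into independent blocks, identically distributed from the second one on. The level of the walk is less than $u(X_{\tau_j})$ before $\tau_j$, and at least $u(X_{\tau_j})$ afterwards. Estimates like the next one appear in \cite[Section 4]{FH}.

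\begin{proposition}\label{p:reg}
The diameter of each block exceeds $k$ with $\Pb$-probability at most $C\exp(-ck^{1/12})$.
\end{proposition}

\begin{proof}
We work in the unconditioned environment. At each strict record of the level, a candidate follows within two steps with conditional probability at least $c$. So the level gained while waiting for a candidate has an exponential tail.

Suppose that, after a candidate, the walk gains a level in $[k,k+1)$ and then descends below the candidate. By Propositions~\ref{p:perc}(i) and \ref{p:FH}, except with probability $Ce^{-ck}$, it first gains $k$ at one of $O(k^6)$ vertices. From that vertex it must leave a box of height of order $k$ elsewhere than through the top. So the gain after a failed candidate also has an exponential tail.

The number of failed candidates has a geometric tail. Hence the level gained in a block exceeds $k$ with probability at most $Ce^{-c\sqrt k}$. If the gain is at most $k$ and the diameter exceeds $Ck^6$, then the exceptional event of Proposition~\ref{p:FH} occurs.
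\end{proof}

Consider the walk on a finite connected network, stopped on a set that is identified to one vertex. Let $R(v)$ be the effective resistance from $v$ to that vertex, and $R(y,v)$ the effective resistance between $y$ and $v$. Effective resistance is a metric, and the expected number $\mathcal G(y,v)$ of visits to $v$ from $y$ satisfies \cite[Chapter 2]{LP}
\begin{equation}\label{e:green}
\frac{\mathcal G(y,v)}{\pi(v)}=\frac{R(y)+R(v)-R(y,v)}2\le\min(R(y),R(v)).
\end{equation}

\begin{lemma}\label{l:mart}
Let $D$ be a martingale whose increments have a constant positive conditional variance and uniformly exponential conditional tails. Let $b\le D_0$ and $j\ge2$, and let $\sigma_b$ be the first time when $D<b$.
\begin{itemize}
\item[(i)] $P(\sigma_b>j)\le C(D_0-b+\log j)/\sqrt j$.
\item[(ii)] For each stopping time $N\le j$, $\;|E[D_N;\sigma_b>N]-D_0|\le|b|+C\log j$.
\end{itemize}
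\end{lemma}

\begin{proof}
The largest absolute value $\Delta$ among the first $j$ increments satisfies $E\Delta^2\le C(\log j)^2$. Optional stopping at $N\wedge\sigma_b$ gives (ii).

For (i), assume that $b=0$ and $D_0<\sqrt j$. Let $N$ be the minimum of $j$ and the exit time from $[0,\sqrt j)$. Then $ED_N^+\le D_0+E\Delta$, and
\[
cEN\le ED_N^2\le\sqrt j\,(ED_N^++E\Delta)+2E\Delta^2 .
\]
Conclude with $P(\sigma_0>j)\le P(D_N\ge\sqrt j)+P(N=j)$ and Markov's inequality.
\end{proof}

\end{document}
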